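\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\Sph}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[H\"older continuous maps between balls]{H\"older continuous mappings, the Schwarz lemma and proper holomorphic maps between balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
We prove that a proper holomorphic map from the unit ball of $\C^n$ to the unit ball of $\C^N$, $2\le n\le N\le 2n-2$, is linear up to automorphisms if it is H\"older continuous with exponent $\frac12$ near one boundary point. In fact, a certain exponent $\gamma_n<\frac12$ is enough. Huang's linearity theorem requires two derivatives. The proof combines a quadratic estimate for H\"older continuous mappings with a Liouville theorem: if $N\le 2n-1$, then a holomorphic map between the balls whose differential is bounded below in the hyperbolic metrics is totally geodesic.
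\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to carry an idea from the analysis of H\"older continuous mappings into the Heisenberg groups over to several complex variables. We use it to solve the linearity problem for proper holomorphic maps between balls with H\"older continuous boundary values. We first describe the problem, and then go through the sections and explain the ideas. The standard tools of Section~\ref{S2} are discussed last.

Let $\B^n$ be the unit ball in $\C^n$, $n\ge 2$. A holomorphic map $F:\B^n\to\B^N$ is called \emph{totally geodesic}, or linear, if it is the embedding $z\mapsto(z,0)$ composed with automorphisms of the two balls. Alexander \cite{Al} proved that for $N=n$ all proper holomorphic maps are of this kind. This fails already for $N=n+1$: Dor \cite{Dor} and Hakim \cite{Hak} constructed proper holomorphic maps that are continuous up to the boundary and are not totally geodesic.

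On the other hand, smoothness at the boundary restores rigidity in low codimension. Webster \cite{We} proved that proper holomorphic maps of class $C^3$ up to the boundary are totally geodesic when $N=n+1\ge4$, and Cima and Suffridge \cite{CS} replaced $C^3$ by $C^2$. Faran \cite{Fa} reached the range $N\le 2n-2$ for maps that are holomorphic across the boundary, and the work of Forstneri\v c \cite{Fo} reduced his assumption to $C^{N-n+1}$. Finally, Huang \cite{Hu} proved that $C^2$ suffices for all $N\le 2n-2$. This range is optimal, because of the Whitney map
\begin{equation}\label{whitney}
\B^n\ni z\mapsto (z_1,\dots,z_{n-1},\,z_nz_1,\dots,z_nz_n)\in\B^{2n-1}.
\end{equation}

What happens between $C^0$ and $C^2$ is a long-standing problem; see \cite{FoS,Hu} for background. The proofs just mentioned differentiate the boundary map at least twice and, to our knowledge, even the case of $C^1$ maps has been open. The closest result in the H\"older class that we know is \cite{HPSSWZ}. It concerns exponents larger than $\frac12$, and maps with a large group of symmetries. Our main result is the following (Theorem~\ref{main}).

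\smallskip
\emph{For every $n\ge2$ there is $\gamma_n<\frac12$ such that, if $n\le N\le 2n-2$, then every proper holomorphic map $F:\B^n\to\B^N$ that is of class $C^{0,\gamma_n}$ near one boundary point is totally geodesic.}
\smallskip

Thus no derivatives are needed, and the threshold for rigidity lies strictly below $\frac12$. We obtain $\gamma_n$ by compactness, and we do not determine its optimal value.

The starting point is in Section~\ref{S3}. Haj\l asz, Mirra and Schikorra \cite[Theorem~7.2]{HMS}, following \cite{HS}, showed that the mollification $f_\eps$ of a $\gamma$-H\"older continuous mapping into the Heisenberg group satisfies
$$
\Vert f_\eps^*\alpha\Vert_\infty\lesssim\eps^{2\gamma-1},
$$
where $\alpha$ is the contact form. The exponent is doubled because $f$ obeys a quadratic constraint, so that its averages violate the constraint only by the square of the oscillation. The same mechanism appears in \cite{CET}. The boundary of the ball is the compact model of the Heisenberg group, and a holomorphic map is a mollification of its own boundary values. We apply the idea to the constraint $|F|^2=1$. For the function
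$$
u_F(z)=\log\frac{1-|F(z)|^2}{1-|z|^2}
$$
it gives $e^{u_F}\lesssim(1-|z|)^{2\gamma-1}$ if $\gamma<\frac12$, and continuity of $u_F$ up to the boundary if $\gamma>\frac12$.

The Levi form of $u_F$ is the difference between the hyperbolic metric of $\B^n$ and the pullback of the hyperbolic metric of $\B^N$. For smooth maps its boundary values were used by Yuan and Zhang \cite{YZ}. We work only inside the ball. Let $\mu_F(z)\in[0,1]$ be the square of the smallest singular value of $dF_z$ in the hyperbolic metrics. In Section~\ref{S4} we prove a Liouville theorem (Theorem~\ref{liouville}).

\smallskip
\emph{If $N\le 2n-1$ and $\inf\mu_F>0$, then $F$ is totally geodesic.}
\smallskip

Cao and Mok \cite{CM} proved this, using Chern classes, for lifts of holomorphic immersions of compact ball quotients. Here there is no group. At a point where $\mu_F$ is minimal we compare a coordinate function with the transversal part of $dF$ along holomorphic arcs. A blow-up then produces a holomorphic function that violates the maximum principle. The passage from arcs to the blow-up is borrowed from the theory of integral closure of ideals \cite{LT}.

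Section~\ref{S5} treats the range $N\le2n-2$. Here $\log\mu_F$ satisfies a minimum principle on hyperplane sections of the ball. The computation is of the Chern--Lu type \cite{Lu}, except that it is made at a minimum. Together with the Liouville theorem it shows that, unless $F$ is totally geodesic, $dF$ degenerates near every boundary point. Close to each point of degeneration $u_F$ increases by a fixed amount. Iterating this we find that $e^{u_F}$ grows at least like a fixed negative power of $1-|z|$ along a sequence (Theorem~\ref{growth}).

In Section~\ref{S6} we compare this growth with the estimate of Section~\ref{S3} and obtain the main result. We also prove a result for immersions in the borderline dimension $N=2n-1$.

Section~\ref{S2} collects facts about automorphisms of the ball, the Schwarz lemma and analytic sets. Apart from these textbook facts, the paper is self-contained.

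\section{Preliminaries}\label{S2}

\subsection{Notation}
Throughout the paper $2\le n\le N$, and $F$ and $G$ are holomorphic maps from $\B^n$ to $\B^N$. We write $\Sph=\partial\B^n$ and $\langle z,w\rangle=\sum z_j\bar w_j$. The notation $A\lesssim B$ means that $A\le CB$ for a constant $C$, and $C^{0,\gamma}$ is the class of $\gamma$-H\"older continuous mappings. An \emph{arc} is a holomorphic map $c$ defined in a disc centered at $0\in\C$. We say that it passes through $c(0)$.

\subsection{Automorphisms and the hyperbolic metric}
For the facts in this subsection see \cite[Chapters~2 and~8]{Ru}. For $a\in\B^n$ let $P_a$ be the orthogonal projection onto $\C a$, and let
$$
\varphi_a(z)=\frac{a-P_az-\sqrt{1-|a|^2}\,(z-P_az)}{1-\langle z,a\rangle}.
$$
This is an involutive automorphism of $\B^n$ that exchanges $0$ and $a$. It maps sections of the ball by complex hyperplanes to such sections, and
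\begin{equation}\label{phi}
1-|\varphi_a(z)|^2=\frac{(1-|a|^2)(1-|z|^2)}{|1-\langle z,a\rangle|^2},
\qquad
|\varphi_a(z)-a|\le\frac{\sqrt{1-|a|^2}}{|1-\langle z,a\rangle|}.
\end{equation}
In particular, if $a\to\xi\in\Sph$, then $\varphi_a\to\xi$ uniformly on compact sets. Automorphisms are isometries of the hyperbolic metric
\begin{equation}\label{metric}
\Vert v\Vert_z^2=\frac1{1-|z|^2}\left(|v|^2+\frac{|\langle v,z\rangle|^2}{1-|z|^2}\right).
\end{equation}
The corresponding distance $d$ satisfies $2d(0,z)=\log\frac{1+|z|}{1-|z|}$, and radii are geodesics. The Schwarz lemma says that holomorphic maps between balls increase neither $\Vert\cdot\Vert$ nor $d$. In particular, $|F(z)|\le|z|$ if $F(0)=0$.

\subsection{Consequences of the Schwarz lemma}
\begin{definition}
For $z,a\in\B^n$ we set
$$
\mu_F(z)=\min_{v\ne0}\frac{\Vert dF_zv\Vert^2_{F(z)}}{\Vert v\Vert_z^2},
\qquad
u_F(z)=\log\frac{1-|F(z)|^2}{1-|z|^2},
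\qquad
F^a=\varphi_{F(a)}\circ F\circ\varphi_a.
$$
\end{definition}
Then $0\le\mu_F\le1$, $F^a(0)=0$ and $\mu_{F^a}=\mu_F\circ\varphi_a$. By \eqref{phi},
\begin{equation}\label{cocycle}
u_F(\varphi_a(z))=u_F(a)+u_{F^a}(z)+\log\frac{|1-\langle z,a\rangle|^2}{|1-\langle F^a(z),F(a)\rangle|^2}.
\end{equation}
The maps $G$ with $G(0)=0$ form a compact set in the topology of locally uniform convergence. The quantities $\mu_G(z)$ and $u_G(z)$ are continuous functions of $(G,z)$.

\begin{lemma}\label{schwarz}
If $G(0)=0$, $|v|=1$ and $|dG_0v|=1$, then $G(\lambda v)=\lambda\,dG_0v$ for $|\lambda|<1$. Consequently, if $\mu_F(a)=1$ at one point $a$, then $F$ is totally geodesic.
\end{lemma}
\begin{proof}
The map $\lambda\mapsto G(\lambda v)/\lambda$ has norm at most $1$, and norm $1$ at $\lambda=0$, so it is constant. If $\mu_F(a)=1$, this applies to $G=F^a$ and every unit vector $v$. Hence $F^a$ is a linear isometry.
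\end{proof}

It follows that composing $F$ with the embedding $z\mapsto(z,0)$ into a larger ball changes neither $\mu_F$, nor $u_F$, nor the property of being totally geodesic.

\begin{lemma}\label{osc}
For every $\mu_0\in(0,1)$ there is $\eps(\mu_0)>0$ such that $\mu_F(a)\le\mu_0$ implies
$$
\max_{|z|=1/2}u_F(\varphi_a(z))\ge u_F(a)+\eps(\mu_0).
$$
\end{lemma}
\begin{proof}
Let $G=F^a$ and $s=\sqrt{\mu_0}$, and let $p$ be a unit vector with $|dG_0p|\le s$. Apply the Schwarz--Pick lemma to the functions $\langle G(\lambda p),\eta\rangle/\lambda$, where $|\eta|=1$. We get
$$
|G(\lambda p)|\le\frac12\cdot\frac{2s+1}{2+s}<\frac12\qquad\text{for }|\lambda|=\frac12.
$$
Thus $u_G(\lambda p)\ge\eps(\mu_0)>0$ on this circle. For $z=\lambda p$ the last term of \eqref{cocycle} is harmonic in $\lambda$ and vanishes at $\lambda=0$. It remains to average \eqref{cocycle} over the circle.
\end{proof}

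\begin{lemma}\label{monotone}
Suppose that $G(0)=0$ and let $D(z)=d(0,z)-d(0,G(z))$. Then $D$ is non-decreasing along radii, and
\begin{equation}\label{uD}
u_G(z)=2D(z)-2\log\frac{1+|z|}{1+|G(z)|}.
\end{equation}
\end{lemma}
\begin{proof}
If $z$ lies on the segment from $0$ to $z'$, then
$$
d(0,G(z'))-d(0,G(z))\le d(G(z),G(z'))\le d(z,z')=d(0,z')-d(0,z).
$$
The identity \eqref{uD} follows from the formula for $d(0,\cdot)$.
\end{proof}

\subsection{Analytic sets}
Let $X$ and $X'$ be analytic subsets of a complex manifold. We use the following standard facts; see \cite{Ch}, and also \cite{LT} for (A3).
\begin{itemize}
\item[(A1)] If $X$ has pure dimension $k$, then the common zero set in $X$ of $m$ holomorphic functions has dimension at least $k-m$ at each of its points.
\item[(A2)] The closure of $X\setminus X'$ is an analytic set.
\item[(A3)] Through each point of $X'$ that lies in the closure of $X\setminus X'$ there passes an arc $c$ with $c(t)\in X\setminus X'$ for $t\ne0$.
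\item[(A4)] If $X$ is irreducible, then a holomorphic function on $X$ whose modulus attains a maximum is constant. Compact analytic subsets of a ball are finite.
\end{itemize}

\section{H\"older continuous mappings into the sphere}\label{S3}

The next result is the counterpart of \cite[Theorem~7.2]{HMS}, with the Poisson kernel as the mollifier. In one variable, identities like \eqref{variance} are familiar from the theory of the Garsia norm; see \cite{Dy}.

\begin{proposition}\label{quadratic}
Let $U\subset\C^n$ be an open neighborhood of $\xi_0\in\Sph$. Suppose that $F$ extends to a mapping of class $C^{0,\gamma}$ on $U\cap\overline{\B}{}^n$, and that $|F|=1$ on $U\cap\Sph$.
\begin{itemize}
\item[(a)] If $0<\gamma<\frac12$, then $1-|F(z)|^2\lesssim(1-|z|)^{2\gamma}$ for $z\in\B^n$ near $\xi_0$.
\item[(b)] If $\frac12<\gamma\le1$ and $\overline{\B}{}^n\subset U$, then $u_F$ extends continuously to $\overline{\B}{}^n$.
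\end{itemize}
\end{proposition}
\begin{remark}
H\"older continuity alone gives only $1-|F(z)|^2\lesssim(1-|z|)^{\gamma}$, which would not suffice for our purposes.
\end{remark}
\begin{proof}
For $\xi\in\Sph$ near $\xi_0$ let $f(\lambda)=F(\lambda\xi)$. This bounded holomorphic map of the disc is the Poisson integral of its boundary values, which exist almost everywhere. Let
$$
\omega_\xi(\theta)=2\re\big(1-\langle f(e^{i\theta}),f(1)\rangle\big),\qquad|\theta|\le\pi.
$$
Then $0\le\omega_\xi\le4$. If $e^{i\theta}\xi\in U$, then both vectors have length one, so $\omega_\xi(\theta)=|f(e^{i\theta})-f(1)|^2$. Hence $\omega_\xi(\theta)\lesssim|\theta|^{2\gamma}$ for all $\theta$, uniformly for $\xi$ near $\xi_0$. Since $|f(1)|=1$, we have
\begin{equation}\label{variance}
\begin{split}
1-|f(r)|^2+|f(r)-f(1)|^2&=2\re\big(1-\langle f(r),f(1)\rangle\big)\\
&=\frac1{2\pi}\int_{-\pi}^\pi\frac{1-r^2}{|e^{i\theta}-r|^2}\,\omega_\xi(\theta)\,d\theta.
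\end{split}
\end{equation}
For $r\ge\frac12$ we have $|e^{i\theta}-r|^2\gtrsim(1-r)^2+\theta^2$. If $\gamma<\frac12$, the right hand side of \eqref{variance} is therefore bounded by $C(1-r)^{2\gamma}$, which proves (a).

In case (b) the estimates are uniform in $\xi\in\Sph$. Divide \eqref{variance} by $1-r^2$. The term $|f(r)-f(1)|^2/(1-r^2)$ tends to $0$ uniformly as $r\to1$. For $\theta\ne0$ the integrand $\omega_\xi(\theta)|e^{i\theta}-r|^{-2}$ is continuous in $(r,\xi)\in[\frac12,1]\times\Sph$, and it is dominated by the integrable function $C|\theta|^{2\gamma-2}$. Thus $e^{u_F}$ extends continuously to the closed ball. Finally, $u_F$ is bounded below, by \eqref{cocycle} with $a=0$ and the inequality $u_{F^0}\ge0$.
\end{proof}

\begin{corollary}\label{asymptotic}
If $F$ is proper and of class $C^{0,\gamma}$ on $\overline{\B}{}^n$ for some $\gamma>\frac12$, then $\mu_F(a)\to1$ as $|a|\to1$.
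\end{corollary}
\begin{proof}
The function $u_F$ is uniformly continuous, and $|\varphi_a(z)-a|\le2\sqrt{1-|a|^2}$ for $|z|=\frac12$ by \eqref{phi}. Now apply Lemma~\ref{osc}.
\end{proof}

\section{A Liouville theorem for immersions}\label{S4}

\begin{theorem}\label{liouville}
Let $N\le2n-1$. If $\inf_{\B^n}\mu_F>0$, then $F$ is totally geodesic.
\end{theorem}
\begin{remark}
If $F$ is the lift of a holomorphic immersion of a compact quotient of $\B^n$ into a quotient of $\B^N$, then $\mu_F$ is positive, continuous and invariant. So Theorem~\ref{liouville} contains the theorem of Cao and Mok \cite{CM} for compact quotients.
\end{remark}
\begin{remark}\label{dangelo}
The theorem is false for $N=2n$. For $0<s<1$, D'Angelo's map \cite{DA}
$$
z\mapsto\big(z_1,\dots,z_{n-1},\sqrt{1-s^2}\,z_n,\,sz_nz_1,\dots,sz_nz_n\big)
$$
is a proper polynomial immersion with $\mu_F(0)=1-s^2$. By Corollary~\ref{asymptotic} it satisfies $\inf\mu_F>0$.
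\end{remark}

The proof is given in Section~\ref{S43}, after two preparatory steps. We may and do assume in this section that $N=2n-1$.

\subsection{Extremal mappings}
Fix $0\le\ell<n$ and $0<\sigma<1$. We write
$$
z=(x,y)\in\C^\ell\times\C^{n-\ell},\qquad F=(f,g)\in\C^\ell\times\C^{N-\ell},\qquad M(x)=\partial_yg(x,0).
$$
The first basis vectors of $\C^{n-\ell}$ and of $\C^{N-\ell}$ are both denoted by $e_1$. If $\ell=0$, then $\B^\ell$ is a point.

\begin{definition}
The map $F$ is \emph{extremal} if
\begin{itemize}
\item[(E1)] $\mu_F\ge\sigma^2$ in $\B^n$,
\item[(E2)] $F(x,0)=(x,0)$ for $x\in\B^\ell$,
\item[(E3)] the operator norm of $M(0)$ is less than $1$, and $M(0)e_1=\sigma e_1$.
\end{itemize}
\end{definition}

\begin{lemma}\label{exists}
If Theorem~\ref{liouville} fails, then there is an extremal map for some $\ell$ and $\sigma$.
\end{lemma}
\begin{proof}
Let $F$ be a counterexample. By Lemma~\ref{schwarz}, $\sigma^2:=\inf\mu_F<1$. Choose $a_j$ with $\mu_F(a_j)\to\sigma^2$, and let $G$ be a subsequential limit of $F^{a_j}$. Then $G(0)=0$ and $\mu_G\ge\sigma^2=\mu_G(0)$. After unitary changes of coordinates, $dG_0$ is diagonal, its first $\ell$ entries equal $1$, the next one equals $\sigma$, and the remaining ones lie in $[\sigma,1)$. Lemma~\ref{schwarz} gives (E2).
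\end{proof}

\begin{lemma}\label{block}
If $F$ is extremal, then for all $x\in\B^\ell$ and $0\ne\eta\in\C^{n-\ell}$,
$$
\partial_yf(x,0)=0,\qquad\sigma|\eta|\le|M(x)\eta|<|\eta|.
$$
Moreover, $M(0)^*e_1=\sigma e_1$.
\end{lemma}
\begin{proof}
We have $\Vert(\zeta,\eta)\Vert_{(x,0)}^2=\Vert\zeta\Vert_x^2+|\eta|^2/(1-|x|^2)$ and
$$
dF_{(x,0)}(\zeta,\eta)=\big(\zeta+\partial_yf(x,0)\eta,\,M(x)\eta\big).
$$
The Schwarz lemma, applied with arbitrarily large $\zeta$, forces $\partial_yf(x,0)=0$. Taking $\zeta=0$ we get $\sigma|\eta|\le|M(x)\eta|\le|\eta|$. The upper bound is strict at $x=0$, and hence everywhere by the maximum principle. The Hermitian matrix $M(0)^*M(0)-\sigma^2I$ is non-negative and its quadratic form vanishes at $e_1$. Hence $M(0)^*M(0)e_1=\sigma^2e_1$, which gives the last claim.
\end{proof}

With an extremal map $F$ we associate the analytic sets
\begin{gather*}
Z=\{x\in\B^\ell:\ M(x)e_1=\sigma e_1\},\\
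Y=\{(z,[v])\in\B^n\times\PP^{n-1}:\ df_zv=0\}.
\end{gather*}
Note that $0\in Z$. By Lemma~\ref{block}, the points $q_x=\big((x,0),[(0,e_1)]\big)$ belong to $Y$. Write $g=(g_1,g')\in\C\times\C^m$, where $m=2n-2-\ell\ge1$. On the part of $Y$ where the denominator does not vanish we define
$$
\Psi(z,[v])=\frac{dg'_zv}{d(g_1)_zv}\in\C^m.
$$
Clearly $\Psi(q_x)=0$ for $x\in Z$. We regard $y_1$, the first coordinate of $y$, as a function on $Y$.

\begin{proposition}\label{local}
Let $F$ be extremal and $x_0\in Z$. Then $q_{x_0}$ has an open neighborhood in $Y$ that is a complex manifold of dimension $m+1$, on which $\Psi$ is holomorphic, $dy_1\ne0$, and the following holds.
\begin{itemize}
\item[(a)] Every zero of $\Psi$ is of the form $q_x$ with $x\in Z$.
\item[(b)] For every arc $c$ through $q_{x_0}$ with $\Psi\circ c\not\equiv0$,
$$
\lim_{t\to0}\frac{|y_1(c(t))|^2}{|\Psi(c(t))|^2}\le\frac{1-|x_0|^2}{1-\sigma^2}.
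$$
\end{itemize}
\end{proposition}
\begin{proof}
Assume first that $x_0=0$, and write $M=M(0)$. Near $q_0$ we normalize $v=(v',1,w)\in\C^\ell\times\C\times\C^{n-\ell-1}$. By (E2) and Lemma~\ref{block},
$$
f(z)=x+O(|y|^2),\qquad g(z)=My+O(|z||y|).
$$
The equation $df_zv=0$ therefore determines $v'$ as a holomorphic function of $(z,w)$, and $v'=O(|y|)$. Thus $(z,w)$ are coordinates on $Y$ near $q_0$. Their number is $2n-\ell-1=m+1$, and $y_1$ is one of them. Let $A=d(g_1)_zv$. Then $A(q_0)=\sigma$, so $\Psi$ is holomorphic near $q_0$, and
$$
dF_zv=A\cdot(0,1,\Psi).
$$

In the following expansions $(z,w)\to0$, and hence also $\Psi\to0$. Since $|F|^2=|x|^2+|My|^2+O(|z||y|^2)$, we have
$$
u_F(z)=|y|^2-|My|^2+o(|y|^2).
$$
Since $M^*e_1=\sigma e_1$, we have $g_1(z)=\sigma y_1+o(|y|)$. Consequently,
$$
\langle(0,1,\Psi),F(z)\rangle=\sigma\bar y_1+o(|y|),\qquad\langle v,z\rangle=\bar y_1+o(|y|).
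$$
Now (E1) and \eqref{metric} yield
$$
\sigma^2\le\frac{\Vert dF_zv\Vert^2_{F(z)}}{\Vert v\Vert_z^2}
\le|A|^2e^{-u_F(z)}\,\frac{1+|\Psi|^2+\sigma^2|y_1|^2+o(|y|^2)}{1+|w|^2+|y_1|^2+o(|y|^2)}.
$$
Taking logarithms we obtain
$$
(1-\sigma^2)|y_1|^2+|w|^2+|y|^2-|My|^2\le|\Psi|^2+\log\frac{|A|^2}{\sigma^2}+o(|y|^2+|w|^2).
$$
The norm of $M$ is less than $1$, so the error term can be absorbed. Thus there is $b>0$ such that near $q_0$
\begin{equation}\label{key}
(1-\sigma^2)|y_1|^2+b\,(|y|^2+|w|^2)\le|\Psi|^2+\log\frac{|A|^2}{\sigma^2}.
\end{equation}
Along any arc through $q_0$, the last term is a harmonic function that vanishes at $t=0$.

Suppose that $\Psi\equiv0$ on such an arc. By \eqref{key} the harmonic function is non-negative, so it is zero. Hence $A\equiv\sigma$, $y\equiv0$ and $w\equiv0$ on the arc. By (A3), the set $\{\Psi=0\}$ is contained near $q_0$ in $\{y=0,\ w=0,\ A=\sigma\}$. A point of this set with $\Psi=0$ is a point $q_x$ with $M(x)e_1=(A,A\Psi)=\sigma e_1$. This proves (a).

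If $\Psi\circ c\not\equiv0$, then $\Psi(c(t))=t^\nu(\theta+O(t))$ with $\nu\ge1$ and $\theta\ne0$. Averaging \eqref{key} over small circles gives
$$
(1-\sigma^2)\int_{|t|=r}|y_1\circ c|^2\le\int_{|t|=r}|\Psi\circ c|^2.
$$
Therefore $y_1(c(t))=t^\nu(\zeta+O(t))$ with $(1-\sigma^2)|\zeta|^2\le|\theta|^2$, which is (b).

Now let $x_0\in Z$ be arbitrary. Put $a=(x_0,0)$ and $\tilde F=(\tilde f,\tilde g)=F^a$, and mark the objects associated with $\tilde F$ by a tilde. Both $\varphi_a$ and $\varphi_{F(a)}$ have the form
$$
(x,y)\mapsto(\varphi_{x_0}(x),\lambda(x)y),\qquad\lambda(x)=-\frac{\sqrt{1-|x_0|^2}}{1-\langle x,x_0\rangle}.
$$
Hence
\begin{equation}\label{conj}
f\circ\varphi_a=\varphi_{x_0}\circ\tilde f,\qquad g\circ\varphi_a=(\lambda\circ\tilde f)\,\tilde g.
\end{equation}
It follows that $\tilde F(x,0)=(x,0)$ and $\tilde M=M\circ\varphi_{x_0}$. By Lemma~\ref{block}, $\tilde F$ is extremal, and $\tilde Z=\varphi_{x_0}(Z)$.

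Let $\Phi(z,[v])=(\varphi_a(z),[d(\varphi_a)_zv])$. By \eqref{conj}, $\Phi$ maps $\tilde Y$ biholomorphically onto $Y$, and it maps $q_x$ to $q_{\varphi_{x_0}(x)}$. If $d\tilde f_zv=0$, then $d(g\circ\varphi_a)_zv=\lambda(\tilde f(z))\,d\tilde g_zv$, so $\Psi\circ\Phi=\tilde\Psi$. Finally, $y_1\circ\Phi=\lambda(x)y_1$ and $|\lambda(0)|^2=1-|x_0|^2$. The claims for $F$ at $x_0$ thus follow from those for $\tilde F$ at $0$. We shrink the neighborhood, if necessary, to keep $dy_1\ne0$.
\end{proof}

\subsection{Blowing up the zero set}
\begin{lemma}\label{blowup}
Let $W$ be a complex manifold of pure dimension $m+1\ge2$. Let $\Psi:W\to\C^m$ and $h:W\to\C$ be holomorphic, and let $Z_0=\Psi^{-1}(0)$. Assume that
\begin{itemize}
\item[(i)] $h=0$ on $Z_0$, and $dh\ne0$ everywhere;
\item[(ii)] compact analytic subsets of $Z_0$ are finite;
\item[(iii)] there is a continuous function $\rho:Z_0\to[0,\infty)$ such that $\{\rho\ge\eps\}$ is compact for every $\eps>0$, and
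$$
\lim_{t\to0}\frac{|h(c(t))|}{|\Psi(c(t))|}\le\rho(c(0))
$$
for every arc $c$ with $c(0)\in Z_0$ and $\Psi\circ c\not\equiv0$.
\end{itemize}
Then $Z_0$ is empty.
\end{lemma}
\begin{proof}
Denote points of $\PP^m$ by $[\theta:\zeta]$, where $\theta\in\C^m$ and $\zeta\in\C$. Let $\Gamma\subset W\times\PP^m$ be the closure of the graph of $[\Psi:h]$ over $W\setminus Z_0$. This graph is obtained by removing $Z_0\times\PP^m$ from the analytic set where $(\Psi,h)$ is a multiple of $(\theta,\zeta)$. By (A2), $\Gamma$ is an analytic set, and it has pure dimension $m+1$. Let $E=\Gamma\cap(Z_0\times\PP^m)$. Through each point of $E$ there passes, by (A3), an arc that otherwise lies in the graph. Hence (iii) gives
\begin{equation}\label{onE}
|\zeta|\le\rho(q)|\theta|\qquad\text{for all }(q,[\theta:\zeta])\in E.
\end{equation}

Suppose that $q_*\in Z_0$. By (i) there is an arc $c$ through $q_*$ with $h(c(t))=t$, and it avoids $Z_0$ for $t\ne0$. Therefore $(q_*,[\theta_*:1])\in E$, where $\theta_*=(\Psi\circ c)'(0)$. By \eqref{onE}, $\theta_*\ne0$. After a unitary change of coordinates in $\C^m$ we may assume that $\theta_*$ is a multiple of $e_1$. Let
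$$
\Sigma=\{(q,\zeta)\in Z_0\times\C:\ (q,[e_1:\zeta])\in E\}.
$$
This is a closed analytic subset of $W\times\C$, and $\zeta$ does not vanish identically on it. In the part of $\Gamma$ where $\theta_1\ne0$ we have $\Psi_j=\Psi_1\theta_j/\theta_1$. So $\Sigma$ is cut out from this part by the $m$ equations
$$
\Psi_1=0,\qquad\theta_2/\theta_1=\dots=\theta_m/\theta_1=0.
$$
By (A1), $\Sigma$ has positive dimension at each of its points.

By \eqref{onE}, $|\zeta|\le\rho(q)$ on $\Sigma$. Since $\rho$ is bounded, the sets $\Sigma\cap\{|\zeta|\ge\eps\}$ are compact for $\eps>0$. Thus $|\zeta|$ attains a positive maximum on $\Sigma$. By (A4), $\zeta$ is a non-zero constant on an irreducible component of $\Sigma$ through a point of maximum. This component is compact and has positive dimension, which contradicts (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{liouville}}\label{S43}
Suppose that the theorem fails, and let $F$ be the extremal map of Lemma~\ref{exists}. Let $W\subset Y$ be the union, over $x_0\in Z$, of the neighborhoods from Proposition~\ref{local}. It is a complex manifold of dimension $m+1$. By Proposition~\ref{local}(a), the zero set of $\Psi$ in $W$ is $Z_0=\{q_x:x\in Z\}$. This is a copy of the closed analytic subset $Z$ of $\B^\ell$. The assumptions of Lemma~\ref{blowup} therefore hold with
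$$
h=y_1,\qquad\rho(q_x)=\Big(\frac{1-|x|^2}{1-\sigma^2}\Big)^{1/2}.
$$
But $q_0\in Z_0$, a contradiction.\qed

\section{Boundary behavior in low codimension}\label{S5}

Throughout this section $N\le2n-2$.

\subsection{Hyperplane sections}
\begin{proposition}\label{slice}
Let $H$ be an affine complex hyperplane that meets $\B^n$. Suppose that $\mu_F>0$ on $H\cap\B^n$, and that $\mu_F(z)\to1$ as $|z|\to1$ with $z\in H\cap\B^n$. Then $F$ is totally geodesic.
\end{proposition}
\begin{proof}
Otherwise $\mu_F<1$ everywhere, by Lemma~\ref{schwarz}. For small $\eps>0$ the function $\log\mu_F(z)+\eps(1-|z|^2)$ takes a negative value on $H\cap\B^n$, and it tends to $0$ at the boundary. Hence it attains its minimum over $H\cap\B^n$ at some point $a$.

Let $G=F^a$ and $\mu=\mu_G(0)\in(0,1)$, and let $p$ be a unit vector with $dG_0^*dG_0p=\mu p$. The set $\varphi_a(H\cap\B^n)$ spans a linear hyperplane $H'$. We have
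$$
\dim H'=n-1>N-n=\dim\big(\C^N/dG_0(\C^n)\big).
$$
So there are $0\ne q\in H'$ and $p'\in\C^n$ such that $d^2G_0(p,q)+dG_0p'=0$. Put
$$
v(t)=p+tp',\qquad V(t)=dG_{tq}v(t),\qquad R(t)=\frac{\Vert V(t)\Vert^2_{G(tq)}}{\Vert v(t)\Vert^2_{tq}}.
$$
Then $V(0)=dG_0p$ and $V'(0)=0$. Also $R(t)\ge\mu_G(tq)$, with equality at $t=0$. Therefore
\begin{equation}\label{test}
\log R(t)+\eps\big(1-|\varphi_a(tq)|^2\big)
\end{equation}
has a local minimum at $t=0$.

By \eqref{metric}, with $G=G(tq)$,
\begin{multline*}
\log R=\log|V|^2-\log|v|^2-u_G(tq)\\
+\log\Big(1+\frac{|\langle V,G\rangle|^2}{|V|^2(1-|G|^2)}\Big)
-\log\Big(1+\frac{|\langle v,tq\rangle|^2}{|v|^2(1-|tq|^2)}\Big).
\end{multline*}
Apply $\partial_t\partial_{\bar t}$ at $t=0$. The first term gives $0$, because $V'(0)=0$. The second term is superharmonic. The third term gives $|dG_0q|^2-|q|^2\le0$. The last two terms give
$$
\frac{|\langle dG_0p,dG_0q\rangle|^2}{\mu}-|\langle p,q\rangle|^2=(\mu-1)|\langle p,q\rangle|^2\le0.
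$$
The second summand in \eqref{test} contributes $-\eps|d(\varphi_a)_0q|^2<0$. Thus the Laplacian of \eqref{test} is negative at a local minimum, which is impossible.
\end{proof}

\begin{theorem}\label{degenerate}
If $F$ is not totally geodesic, then
$$
\liminf_{z\to\xi}\mu_F(z)=0\qquad\text{for every }\xi\in\Sph.
$$
\end{theorem}
\begin{proof}
Suppose that $\mu_F\ge b>0$ in $U\cap\B^n$, where $U$ is an open neighborhood of $\xi$. Let $a_j\in\B^n$ converge to a point of $U\cap\Sph$. For large $j$, the map $\varphi_{a_j}$ takes any given compact set into $U$. Hence every subsequential limit $G$ of $F^{a_j}$ satisfies $\mu_G\ge b$ in all of $\B^n$. By Theorem~\ref{liouville}, $\mu_G(0)=1$. It follows that $\mu_F(a_j)\to1$.

If $s<1$ is close to $1$, the hyperplane $H=\{\langle z,\xi\rangle=s\}$ satisfies $H\cap\overline{\B}{}^n\subset U$. By Proposition~\ref{slice}, $F$ is totally geodesic, contrary to the assumption.
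\end{proof}

\subsection{Growth near the boundary}
We first show that the points where $dF$ degenerates can be chosen so that $u_F$ is large.

\begin{lemma}\label{both}
Suppose that $G(0)=0$ and that $G$ is not totally geodesic. For every open set $U$ that meets $\Sph$, and every $\Lambda>0$, there is $z\in U\cap\B^n$ with $\mu_G(z)<\frac12$ and $u_G(z)>\Lambda$.
\end{lemma}
\begin{proof}
By a \emph{box} we mean a set $\{t\eta:\ \eta\in V,\ r<t<1\}$, where $V\subset\Sph$ is non-empty and open and $0<r<1$. Fix a box $Q\subset U$. Let $D$ be as in Lemma~\ref{monotone}, and let $s=\sup_QD$. The function $D$ is continuous and non-decreasing along radii. Hence for every $s'<s$ there is a box $Q'\subset Q$ on which $D>s'$, and we may take it as close to $\Sph$ as we wish.

Suppose that $s<\infty$. Then $|G(z)|\to1$ as $|z|\to1$ in $Q$, so $u_G-2D\to0$ there by \eqref{uD}. We can thus choose $Q'$ so that the oscillation of $u_G$ on $Q'$ is less than the constant $\eps(\frac12)$ of Lemma~\ref{osc}. Let $\eta\in\Sph$ belong to the open set that defines $Q'$. For $a$ close to $\eta$, the map $\varphi_a$ takes $\{|z|\le\frac12\}$ into $Q'$, so $\mu_G(a)>\frac12$. This contradicts Theorem~\ref{degenerate}.

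Therefore $s=\infty$. By \eqref{uD}, $u_G\ge2D-\log4$, so $u_G>\Lambda$ on some box $Q'\subset Q$. By Theorem~\ref{degenerate} this box contains a point where $\mu_G<\frac12$.
\end{proof}

\begin{theorem}\label{growth}
For every $n\ge2$ there is $\kappa_n\in(0,1)$ with the following property. If $N\le2n-2$ and $F$ is not totally geodesic, then
$$
\limsup_{z\to\xi}\frac{1-|F(z)|^2}{(1-|z|^2)^{1-\kappa_n}}=\infty\qquad\text{for every }\xi\in\Sph.
$$
\end{theorem}
\begin{remark}
Neither properness nor boundary regularity is assumed here.
\end{remark}
\begin{proof}
We may assume that $N=2n-2$. Let $\mathcal K$ be the compact set of all maps $G$ with $G(0)=0$ and $\mu_G(0)\le\frac12$. None of them is totally geodesic. By Lemma~\ref{both}, for every $(G,\eta)\in\mathcal K\times\Sph$ there is $z\in\B^n$ such that
\begin{equation}\label{step}
\re\langle z,\eta\rangle<0,\qquad\mu_G(z)<\tfrac12,\qquad u_G(z)>1+\log4.
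\end{equation}
For a fixed $z$ these conditions define an open subset of $\mathcal K\times\Sph$. By compactness there is $r_n<1$, depending only on $n$, such that $z$ can always be chosen with $|z|\le r_n$. The last inequality in \eqref{step} implies $1-|z|^2<\frac14$. We set
$$
L=\log\frac4{1-r_n^2}>1,\qquad\kappa_n=\frac1{2L}.
$$

Let $U$ be a neighborhood of $\xi$. By Theorem~\ref{degenerate} there is $a_0\ne0$ with $\mu_F(a_0)<\frac12$ such that $U$ contains the closed ball with center $a_0$ and radius $2\sqrt{1-|a_0|^2}$.

Suppose that $a_j\ne0$ has been defined and that $\mu_F(a_j)<\frac12$. Then $F^{a_j}\in\mathcal K$. Choose $z_j$ with $|z_j|\le r_n$ that satisfies \eqref{step} for $G=F^{a_j}$ and $\eta=a_j/|a_j|$. Put $a_{j+1}=\varphi_{a_j}(z_j)$, so that $\mu_F(a_{j+1})<\frac12$. Write $\delta_j=1-|a_j|^2$. Since $1\le|1-\langle z_j,a_j\rangle|\le2$, formulas \eqref{phi} and \eqref{cocycle} give
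$$
e^{-L}\delta_j\le\delta_{j+1}\le\frac{\delta_j}4,\qquad|a_{j+1}-a_j|\le\sqrt{\delta_j},\qquad u_F(a_{j+1})\ge u_F(a_j)+1.
$$
In particular $a_{j+1}\ne0$, and the construction continues.

We have $\sum_j\sqrt{\delta_j}\le2\sqrt{\delta_0}$, so all the points $a_j$ lie in $U$. Moreover,
$$
\frac{1-|F(a_j)|^2}{(1-|a_j|^2)^{1-\kappa_n}}=e^{u_F(a_j)}\delta_j^{\kappa_n}\ge e^{u_F(a_0)}\delta_0^{\kappa_n}e^{j/2}\longrightarrow\infty.
$$
Since $U$ was arbitrary, the theorem follows.
\end{proof}

\section{Linearity theorem of Webster, Faran and Huang}\label{S6}

We can now remove the differentiability assumption from the theorems of \cite{We,CS,Fa,Hu}. Let $\kappa_n$ be the constant of Theorem~\ref{growth}, and let
$$
\gamma_n=\frac{1-\kappa_n}2\in\Big(0,\frac12\Big).
$$

\begin{theorem}\label{main}
Let $2\le n\le N\le2n-2$, and let $F:\B^n\to\B^N$ be holomorphic. Suppose that there is an open set $U\subset\C^n$ meeting $\Sph$ such that $F$ extends to a mapping of class $C^{0,\gamma}$ on $U\cap\overline{\B}{}^n$, where $\gamma\ge\gamma_n$, and $|F|=1$ on $U\cap\Sph$. Then $F$ is totally geodesic.
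\end{theorem}

The condition $|F|=1$ is automatic for proper maps, so we have the following special case.

\begin{corollary}\label{half}
Let $2\le n\le N\le2n-2$. If $F:\B^n\to\B^N$ is a proper holomorphic map that is of class $C^{0,1/2}$ up to the boundary, then there are automorphisms $\tau_1$ of $\B^n$ and $\tau_2$ of $\B^N$ such that $(\tau_2\circ F\circ\tau_1)(z)=(z,0)$.
\end{corollary}

\begin{remark}
The Whitney map \eqref{whitney} shows that the bound on $N$ cannot be improved. The examples in \cite{Dor,Hak} show that H\"older continuity cannot be replaced by continuity.
\end{remark}

\subsection{Direct proof for exponents larger than one half}
Suppose that $F$ is proper and of class $C^{0,\gamma}$ on the closed ball, with $\gamma>\frac12$. By Corollary~\ref{asymptotic}, $\mu_F(z)\to1$ as $|z|\to1$. Proposition~\ref{slice}, applied to a hyperplane that passes close to the boundary, shows that $F$ is totally geodesic. This case does not use Section~\ref{S4}.\qed

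\subsection{Proof of Theorem~\ref{main}}
We may assume that $U$ is bounded and that $\gamma=\gamma_n$. Fix $\xi_0\in U\cap\Sph$. By Proposition~\ref{quadratic}(a),
$$
1-|F(z)|^2\lesssim(1-|z|)^{2\gamma_n}\le(1-|z|^2)^{1-\kappa_n}\qquad\text{for $z$ near }\xi_0.
$$
By Theorem~\ref{growth}, $F$ is totally geodesic.\qed

\subsection{The borderline dimension}
Huang and Ji \cite{HJ} proved that, for $n\ge3$, a proper holomorphic map $\B^n\to\B^{2n-1}$ of class $C^2$ up to the boundary is either totally geodesic or equivalent to the Whitney map. We do not obtain this classification for H\"older continuous maps, but we can settle the case of immersions.

\begin{theorem}\label{borderline}
Let $F:\B^n\to\B^{2n-1}$ be a proper holomorphic immersion that is of class $C^{0,\gamma}$ up to the boundary for some $\gamma>\frac12$. Then $F$ is totally geodesic.
\end{theorem}
\begin{proof}
The function $\mu_F$ is positive and continuous, and it tends to $1$ at the boundary by Corollary~\ref{asymptotic}. Hence $\inf\mu_F>0$, and Theorem~\ref{liouville} applies.
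\end{proof}
\begin{remark}
The Whitney map has a critical point at the origin, so the assumption that $F$ is an immersion is needed. By Remark~\ref{dangelo}, the target $\B^{2n-1}$ cannot be replaced by $\B^{2n}$.
\end{remark}

\end{document}
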